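# Few products, few k-fold sums, and number fields of bounded root discriminant

Claude

*Autonomous unpublished manuscript*

## Section 1. The theorem and the plan of its proof

For a finite set $A\subset\mathbb C$, let $kA$ be its $k$-fold sumset, $A^{(k)}$ its $k$-fold product set, and $AA=A^{(2)}$. The root discriminant of a number field $K$ is $\operatorname{rd}(K)=|\operatorname{disc}K|^{1/[K:\mathbb Q]}$. Our result is an inverse theorem.

**Theorem.** *For every $0<\varepsilon<\frac12$ there is $c=c(\varepsilon)>0$, and for every $k\ge2$ there is $C=C(\varepsilon,k)$, with the following property. Let $A\subset\mathbb C$, $|A|=N\ge C$, satisfy*
$$|AA|\le N^{1+c},\qquad |kA|\le N^{c\log k}.\tag{1.1}$$
*Then $A$ is covered by $N^\varepsilon$ dilates $\lambda K$ of a number field $K$, generated by ratios of elements of $A$, such that*
$$C^{-1}\log N\le[K:\mathbb Q]\le C\log N,\qquad \operatorname{rd}(K)\le C.\tag{1.2}$$

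Conversely, fields of large degree and bounded root discriminant contain such sets (Section 7). Hence we get the following.

**Corollary.** *Let $0<c\le c(\frac14)$. A field $L\subset\mathbb C$ contains, for some $k$, arbitrarily large sets satisfying (1.1) if and only if it contains number fields of unbounded degree and bounded root discriminant.*

Erdős and Szemerédi [E-S] conjectured that $\max(|kA|,|A^{(k)}|)\ge N^{k-o(1)}$ for sets of integers. Following work of Chang [Ch], Bourgain and Chang [B-C] obtained an exponent tending to infinity with $k$. Pálvölgyi and Zhelezov [P-Z] raised it to order $\log k/\log\log k$. For real sets with $|AA|\le N^{1+\epsilon(k)}$, see [C-H] and [Ko]. Unbounded growth over $\mathbb C$ follows from [M] and [G-G-M-T].

In 2026 Bloom, Sawin, Schildkraut and Zhelezov [B-S-S-Z] disproved the conjecture over $\mathbb R$. Their construction gives arbitrarily large sets satisfying (1.1), for any $c>0$ and all large $k$. It rests on fields of degree about $\log N$ and bounded root discriminant, as do the later constructions in [R-S-W] and [Hu]. This raises the question whether such fields are needed.

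The closest earlier results known to us concern one fixed number field. Lemley and Chew [L-C] showed that the construction yields no counterexample there, and Zhang, Zeng and Wang [Z-Z-W] treated wider classes of sets. The Theorem answers the question in the range (1.1), with no assumption on the shape of $A$ or on the algebraicity, degrees or heights of its elements.

We fix some notation. For a number field $F$ of degree $n$, let $p$ range over the primes and $\infty$, and let $\sigma$ range over the $n$ embeddings $F\to\overline{\mathbb Q}_p$, where $\overline{\mathbb Q}_\infty=\mathbb C$. The height of a finite set $B\subset F$ is
$$h(B)=\frac1n\sum_{p,\sigma}\max_{b\in B}\log^+|\sigma b|_p .$$
It does not depend on $F$, and $h(b)=h(\{b\})$ is the Weil height. Throughout,
$$Q=\lfloor\sqrt k\rfloor,\qquad h_0=2Q\log Q.$$
Since (1.1) forces $c\log k\ge1$, we may assume $Q\ge100$. Entropy and mutual information are written $H$ and $I$.

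The proof bounds first the heights, then the degree, then the discriminant. In [Ch] and [B-C], one sorts a set of small multiplicative dimension by a few $p$-adic valuations and applies a moment inequality at each prime. We too sort by few valuations. In place of a moment inequality, which loses a power of $k$ each time, we use a coding argument which loses an absolute constant.

**Proposition 1.** *Assume (1.1), with $c$ small and $N$ large in terms of $c$. Then for some $a_0\in A\setminus\{0\}$ there is a set $B\subset a_0^{-1}A$ of nonzero algebraic numbers such that*
$$|B|\ge N^{1-C_0c},\qquad \dim_{\mathbb Q}\operatorname{span}B\le C_0c\log N,\qquad h(b/b')\le h_0\quad(b,b'\in B),$$
*and every $b\in B$ is a unit above every prime $p>Q$. The constant $C_0$ is absolute.*

For a prime $\ell$, call $B$ *$\ell$-separated* if, in some basis of its $\mathbb Q$-span, the coordinate vectors of its elements are $\ell$-integral and distinct modulo $\ell$.

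**Proposition 2.** *For $0<\eta<\frac1{10}$ there is $\gamma>0$ with the following property. Let $B$ be an $\ell$-separated set of $M$ nonzero algebraic numbers, whose $\mathbb Q$-span $V$ has dimension $d$. Suppose that $M$ is large in terms of $\eta,\ell$, and that*
$$|BB|\le M^{1+\gamma},\qquad d\le\gamma\log M.\tag{1.3}$$
*Then $M^{1-3\eta}$ elements of $B$ lie in one dilate of a number field of degree at most $C(\ell)d$.*

**Proposition 3.** *Let $K$ be a number field of degree $n$, generated by a finite set $B\ni1$ with $h(B)\le h$ and $|B|\ge e^{\delta n}$, where $\delta>0$. Then $\operatorname{rd}(K)\le C(h,\delta)$.*

**Proof of the Theorem from Propositions 1–3.** Put $\eta=\varepsilon/10$ and take $B$ from Proposition 1. For small $c\le\eta$ we have $|B|\ge N^{1-\eta}$ and (1.3).

Fix a prime $\ell>\max(Q,2e^{h_0})$. The elements of $\operatorname{span}B$ that are integral above $\ell$ form a free $\mathbb Z_{(\ell)}$-module $\Lambda\supset B$ of full rank. If $b\ne b'$ and $b-b'\in\ell\Lambda$, then
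$$\log\ell\le h(b/b'-1)\le h_0+\log2,$$
which is false. So $B$ is $\ell$-separated, and likewise so is each of its subsets.

Apply Proposition 2 and divide the resulting subset by one of its elements. We obtain a set $B_1\ni1$ with $|B_1|\ge N^{1-4\eta}$, contained in a field of degree $n_1\le C\log N$.

To $b\in B_1$ attach the integers $\lfloor\rho^{-1}\log^+|\sigma b|_p\rfloor$, for $p\le Q$ or $p=\infty$. There are at most $Qn_1$ of them, and their sum is at most $h_0n_1/\rho$. If $\rho=\rho(\varepsilon,k)$ is large, at most $N^\eta$ such vectors exist. Let $B_2$ consist of $1$ and the elements with the most popular vector. Then
$$|B_2|\ge N^{1-5\eta},\qquad h(B_2)\le h_0+Q\rho .$$

Put $K=\mathbb Q(B_2)$. Separation gives $|B_2|\le\ell^{[K:\mathbb Q]}$, so the degree bounds in (1.2) hold. Proposition 3 then bounds $\operatorname{rd}(K)$. Finally, a dilate of $B_2$ lies in $A$, so $A$ meets at most $|AA|/|B_2|\le N^\varepsilon$ cosets of $K^*$. ∎

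Most of the work goes into Proposition 2, where the field generated by $B$ may initially have any degree. We find subvarieties of $V$, rich in points of $B$, whose product has deficient dimension (Section 3). The deficiency is caused by a torus (Section 4). The torus forces many embeddings to agree on a large part of $B$, up to scaling (Section 5).

## Section 2. Reduction to numbers of bounded height

This section proves Proposition 1. Call an absolute value *of the first kind* if it is non-archimedean and $|j|=1$ for $1\le j\le Q$. Call it *of the second kind* if it is $|\sigma(\cdot)|_p$ with $p\le Q$ or $p=\infty$.

**Lemma 2.1.** *Let $A$ be a finite set of nonzero elements of a field of characteristic zero, and let $|\cdot|_1,\dots,|\cdot|_s$ be absolute values of these two kinds. There is $A'\subset A$ with*
$$\log\frac{|A|}{|A'|}=O\Big(s+1+\frac{\log|kA|}{\log k}\Big)$$
*on which those of the first kind are constant and those of the second kind vary by a factor at most $Q$. The implied constant is absolute.*

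We read the sizes of a summand off a sum by counting unlikely branches in a tree. A related decoding for two summands, also using random grids, appears in [Z-Z-W].

**Proof.** **Step 1.** *Cells.* For each $i$ we define a function $\nu_i:A\to\mathbb Z$ and nested partitions into cells, which become coarser as the level $l\in\mathbb Z$ increases.

For the first kind, choose an increasing sequence $(\rho_l)$ of positive numbers containing all $|a|_i$, and define $\nu_i$ by $|a|_i=\rho_{\nu_i(a)}$. The cells of level $l$ are the closed balls of radius $\rho_l$.

For the second kind, put $\nu_i(a)=\lfloor\log_Q|a|_i\rfloor$. If $p\le Q$, the cells are the closed balls of radius $Q^l$. If $p=\infty$, they are the squares of nested grids of side $Q^l$ in $\mathbb C$. Only finitely many levels matter, and we translate these grids by a common vector, uniform modulo the coarsest one. Let $\omega$ denote all the translations.

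For any $x$ and any $a\in A$, the points
$$x+a,\ x+2a,\ \dots,\ x+Qa\tag{2.1}$$
lie in distinct cells of level $\nu_i(a)-2$. With probability at least $1-2/Q$ they lie in a single cell of level $\nu_i(a)+3$.

**Step 2.** *A code.* Let $(a_t,j_t)$, $1\le t\le Q$, be independent and uniform in $A\times\{1,\dots,Q\}$. Write $a=a_1$, $j=j_1$ and
$$y=\sum_tj_ta_t=x+ja .$$
Then $y$ and the points (2.1) lie in $P=\bigcup_{u\le k}uA$, and $|P|\le k|kA|$. By independence and symmetry,
$$I(a;y)\le Q^{-1}\log|P|.\tag{2.2}$$

Write $\nu_i=\nu_i(a)$ and $\nu=(\nu_i)$. Let $g_i=1$ if the points (2.1) lie in one cell of level $\nu_i+3$, and $g_i=0$ otherwise. Put $P_0=P$. If $g_i=1$, let $P_i$ be the intersection of $P_{i-1}$ with that cell; otherwise let $P_i=P_{i-1}$. Each $P_i$ contains the points (2.1) and does not depend on $j$.

Let $m_i(l)$ be the number of points of $P_{i-1}$ in the cell of level $l$ containing $y$. Call $l\in\nu_i(A)$ *steep* if
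$$m_i(l-2)\le Q^{-1/2}m_i(l+3).$$
Let $e_i=1$ if $g_i=1$ and $\nu_i$ is steep, and $e_i=0$ otherwise. Among $Q$ disjoint subsets of a set, at most $Q^{1/2}$ occupy a proportion exceeding $Q^{-1/2}$. Averaging over $j$ therefore gives
$$\mathbb P(e_i=0\mid a)\le2/Q+Q^{-1/2}\le\tfrac12.\tag{2.3}$$

If $e_i=1$, let $n_i$ be the number of steep levels above $\nu_i$; otherwise let $n_i=0$. Using every fifth steep level among those $\ge\nu_i+5$, we get $|P_i|\le Q^{-(n_i-4)/10}|P_{i-1}|$. Hence
$$\sum_in_i\le4s+10\frac{\log|P|}{\log Q}.$$
Counting the possible values of $\xi=(g_i,e_i,n_i)_{i\le s}$, we obtain
$$H(\xi)=O\Big(s+\frac{\log|P|}{\log Q}\Big).\tag{2.4}$$

**Step 3.** *Decoding.* The data $y,\omega,\xi,\nu_1,\dots,\nu_{i-1}$ determine $P_{i-1}$. When $e_i=1$ they also determine $\nu_i$. Let $p_i$ be the conditional probability of the observed $\nu_i$ given only $\nu_1,\dots,\nu_{i-1}$. It is a function of $a$. Gibbs' inequality and (2.3) give
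$$H(\nu\mid y,\omega,\xi)\le\sum_i\mathbb E\big[1_{e_i=0}\log(1/p_i)\big]\le\tfrac12H(\nu).$$
Thus $H(\nu)\le2I(a;y)+2H(\xi)$. Some fibre of $\nu$ has at least $e^{-H(\nu)}|A|$ elements, and the lemma follows from (2.2) and (2.4). ∎

We need two published results.

**Fact 1** (Gowers, Green, Manners and Tao [G-G-M-T]). *If $P\subset\mathbb Z^D$ is finite and $|2P|\le L|P|$, with $L\ge2$, then some subset of size at least $L^{-O(1)}|P|$ has affine dimension $O(\log L)$.*

Adding this subset to $P$ shows that $P$ meets only $L^{O(1)}$ cosets of a subgroup of rank $O(\log L)$. This consequence holds in any finitely generated abelian group. Indeed, let $\bar P$ be the image of $P$ modulo torsion and $f$ the size of the largest fibre. Plünnecke's inequality gives $f|2\bar P|\le|3P|\le L^3f|\bar P|$.

**Fact 2** (Batson, Spielman and Srivastava [B-S-S]). *For an $r$-dimensional space of real functions on a finite probability space, there are at most $4r$ points $x_i$ and weights $s_i\ge0$ such that $\|f\|_2^2\le\sum s_if(x_i)^2\le9\|f\|_2^2$ for all $f$ in the space.*

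If the space contains the constants, then $\sum s_i\le9$, so
$$\|f\|_1\le3\max_i|f(x_i)|.\tag{2.5}$$

**Proof of Proposition 1.** We pigeonhole along $A,2A,4A,\dots$, as is done for products in [B-C]. This gives $P=2^jA$ with $|2P|\le N^{2c}|P|$, and $P$ contains a translate of $A$. Apply Fact 1 additively to $P$ and multiplicatively to $A\setminus\{0\}$. We find a subset of $A\setminus\{0\}$ of size $N^{1-O(c)}$ whose span has dimension $O(c\log N)$ and whose ratios generate a group $\Gamma$ of rank $r=O(c\log N)$. We refine it twice, each time losing a factor $N^{O(c)}$.

Consider the non-archimedean absolute values of $\mathbb C$ that are trivial on $\mathbb Q$. At most $r$ of the homomorphisms $\log|\cdot|:\Gamma\to\mathbb R$ span all the others. Apply Lemma 2.1 to these. A transcendental number has value $\ne1$ under some such absolute value, so all ratios in the resulting subset are algebraic. After dividing by one element, the subset lies in a number field.

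In this field, choose in the same way at most $r$ absolute values that determine, on the remaining ratios, all those with $Q<p<\infty$. Next give the uniform measure to the pairs $(p,\sigma)$ with $p\le Q$ or $p=\infty$. Apply Fact 2 to the span of the constants and the functions $\log|\sigma x|_p$, where $x$ is a ratio. This selects at most $4(r+1)$ absolute values of the second kind.

Apply Lemma 2.1 to both collections together. Every ratio $x$ in the new subset is a unit above all primes $p>Q$. By the product formula and (2.5), $2h(x)\le3Q\log Q$. Dividing once more by an element gives $B$. ∎

## Section 3. Proof of Proposition 2, Part I: Varieties with a deficient product

Let $\beta_0$ be a power of $2$ with $\beta_0\ge16/\eta$, and put
$$\gamma=\frac{\eta}{16\beta_0},\qquad\delta=(\log\ell)^{-2},\qquad\Delta=5d\ell^5 .$$
Let $Z$ be the set of embeddings of $F=\mathbb Q(B)$ into $\overline{\mathbb Q}\subset\mathbb C$. We identify $x\in F$ with $(zx)_{z\in Z}$. Multiplication is then coordinatewise, and $V_{\overline{\mathbb Q}}\subset\overline{\mathbb Q}^Z$ has dimension $d$.

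In this section a *variety* is an irreducible closed subvariety of $V_{\overline{\mathbb Q}}$. It is *rich* if it contains more than $M^{1-\eta}$ points of $B$. Our goal is the following.

**Lemma 3.1.** *There are $1\le m\le\ell^4$ and varieties $X_1,\dots,X_m$, each either rich or a point of $B$, such that*
$$\sum_i\dim X_i-\dim\overline{X_1\cdots X_m}\ge m\delta d.\tag{3.1}$$

The proof takes five steps.

**Step 1.** *A distribution whose products grow slowly.* This step is in the spirit of Raghavan's entropy argument [Ra].

Consider finitely supported random pairs $(a,\omega)$ with $a\in B$. For independent copies, put
$$H_n=H(a_1\cdots a_n\mid\omega_1,\dots,\omega_n),\qquad H_0=0 .$$
Choose a pair for which $H_2-\sqrt2H_1$ is within $1$ of its infimum. We claim that
$$H_1\ge(1-3\gamma)\log M-3,\qquad H_n\le3\sqrt n\log M+2n.\tag{3.2}$$
For the first bound, compare with the uniform distribution on $B$ and use $H_2\ge H_1$ and (1.3).

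For the second, note that
$$D_n=H_n-H_{n-1}=I(a_1;a_1\cdots a_n\mid\omega_1,\dots,\omega_n)$$
is non-increasing in $n$. Compare with the pair $\big(a_1,(\omega_1,\dots,\omega_n,a_1\cdots a_n)\big)$, for which $H_1'=H_1-D_n$. The products $a_1\cdots a_n$ and $a_{n+1}\cdots a_{2n}$ determine $a_1\cdots a_{2n}$. Hence
$$H_2'\le H_2-I(a_1a_{n+1};a_1\cdots a_{2n}\mid\omega_1,\dots,\omega_{2n})=H_2-(H_{2n}-H_{2n-2})\le H_2-2D_{2n}.$$
Therefore $2D_{2n}\le\sqrt2D_n+1$. Iteration gives $D_n\le\sqrt{2/n}\,\log M+2$, and summing proves (3.2).

**Step 2.** *Counting points with multiplicity.* Let $f$ be a polynomial that is nonzero on a variety $X$ of positive dimension. For $b\in X$, let $\operatorname{ord}_bf$ be the largest $q$ with $f\in\mathfrak m_b^q$ in the coordinate ring of $X$. If $\sum n_jX_j$ is the divisor of $f$ on $X$, then Bézout's theorem and the standard local multiplicity inequality give
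$$\sum n_j\deg X_j\le\deg f\cdot\deg X,\qquad\sum n_j\operatorname{mult}_bX_j\ge\operatorname{ord}_bf\cdot\operatorname{mult}_bX\tag{3.3}$$
(see [F]). Here $\operatorname{mult}_bX=0$ for $b\notin X$, and always $\operatorname{mult}_bX\le\deg X$.

Every variety satisfies
$$\sum_{b\in B}\operatorname{mult}_bX\le\ell^{\dim X}\deg X.\tag{3.4}$$
To see this, use the basis of $V$ given by $\ell$-separation, and reduce the projective closure of $X$ at a place above $\ell$. We get an effective cycle of the same dimension and degree, and multiplicities do not decrease under specialization. The points of $B$ reduce to distinct points of $\mathbb F_\ell^d$. So it suffices to prove (3.4) over $\overline{\mathbb F}_\ell$, summing over $\mathbb F_\ell^d$. This follows by induction on dimension from (3.3), with $f=x_i^\ell-x_i$ for a nonconstant coordinate $x_i$.

**Step 3.** *Dimension is bounded by entropy.* Call a finitely supported random point $a$ of a variety $X$ *$\beta$-spread* if
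$$\mathbb E\operatorname{ord}_af\le e^{-\beta}\deg f$$
for every $f$ of degree at most $\Delta$ that is nonzero on $X$. This is automatic when $X$ is a point.

**Claim.** *Let $\beta\le\log\ell$ and $m\le\ell^4$. If $a_i\in X_i$ are independent and $\beta$-spread, then*
$$(\beta-\log(10m))\dim\overline{X_1\cdots X_m}\le2H(a_1\cdots a_m).\tag{3.5}$$

**Proof.** We first adapt the Schwartz–Zippel lemma with multiplicities of [D-K-S-S]. If $f$ is nonzero on $X_1\times\dots\times X_m$ and has degree at most $D\le\Delta$ in each factor, then
$$\mathbb E\operatorname{ord}_{(a_1,\dots,a_m)}f\le mDe^{-\beta}.\tag{3.6}$$

Indeed, view $f$ in $\mathcal O_1\otimes\mathcal O'$, where these are the coordinate rings of $X_1$ and of the product of the other factors. Let $q(b)$ be maximal with $f\in\mathfrak m_b^{q(b)}\otimes\mathcal O'$. A suitable linear functional on $\mathcal O'$ sends $f$ to a nonzero $f_1\in\mathcal O_1$ of degree at most $D$. Then $q(b)\le\operatorname{ord}_bf_1$ for all $b$, so $\mathbb E\,q(a_1)\le De^{-\beta}$.

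For each $b$, a suitable functional on $\mathcal O_1$ vanishing on $\mathfrak m_b^{q(b)+1}$ sends $f$ to a nonzero $f_b\in\mathcal O'$ with the same degree bounds. Since $\mathfrak m_{(b,b')}^q=\sum_{i+j=q}\mathfrak m_b^i\otimes\mathfrak m_{b'}^j$, we have
$$\operatorname{ord}_{(b,b')}f\le q(b)+\operatorname{ord}_{b'}f_b .$$
Induction on $m$ gives (3.6).

Now let $u\ge1$ be the dimension and $H$ the entropy in (3.5). Let $S$ be the set of values of $a_1\cdots a_m$ having probability at least $e^{-2H}$. Then $|S|\le e^{2H}$, and by Markov's inequality $S$ has probability at least $\frac12$. We may assume $|S|^{1/u}\le e^\beta$.

Choose $u$ coordinates that are algebraically independent on $\overline{X_1\cdots X_m}$, and put
$$D=\lceil4u|S|^{1/u}\rceil\le5u|S|^{1/u}\le\Delta .$$
There are more than $(D/u)^u\ge4^u|S|$ monomials of degree at most $D$ in these coordinates. Vanishing to order $u$ at a point imposes fewer than $4^u$ conditions. So some nonzero polynomial in these coordinates, of degree at most $D$, vanishes to order $u$ on $S$.

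Its composition with the product map is nonzero on $\prod X_i$. By (3.6), $u/2\le mDe^{-\beta}$. Thus $|S|^{1/u}\ge e^\beta/(10m)$, which gives (3.5). ∎

**Step 4.** *Decomposition into spread distributions.* Fix $\beta>0$. For a variety $X$ with
$$\deg X\le\Delta^{d-\dim X},\tag{3.7}$$
define a weight on $B$ by
$$w_X(b)=e^{-\beta\dim X}\,\frac{\operatorname{mult}_bX}{\deg X}.$$
A *piece* is either a rich variety satisfying (3.7), with this weight, or a *small set* $X\subset B$, meaning $|X|\le M^{1-\eta}$. A small set is given dimension $0$ and weight $1_X$. Only finitely many weight functions occur.

Take $(a,\omega)$ from Step 1 and fix $\omega$. Let $p$ be the conditional law of $a$. Among finite convex combinations $w=\sum\pi_Xw_X$ of weights of pieces, choose one minimizing $\sum_bp(b)\log(1/w(b))$. Differentiating at the minimum gives
$$\sum_bp(b)\frac{w_X(b)}{w(b)}\le1\tag{3.8}$$
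for every piece, with equality when $\pi_X>0$. The inequality also holds for varieties satisfying (3.7) that are not rich, since their weights are dominated by those of small sets.

Given $\omega$ and $a=b$, select a piece $X$ with probability $\pi_Xw_X(b)/w(b)$. By the equality in (3.8), the law of $a$ given $(\omega,X)$ is $p\,w_X/w$.

If $X$ is a rich variety, this law is $\beta$-spread. Indeed, when $\deg f\le\Delta$, the components $X_j$ in (3.3) satisfy (3.7). So (3.3) and (3.8) give
$$\sum_b\frac{p(b)w_X(b)}{w(b)}\operatorname{ord}_bf\le\frac{e^{-\beta}}{\deg X}\sum_jn_j\deg X_j\sum_b\frac{p(b)w_{X_j}(b)}{w(b)}\le e^{-\beta}\deg f.$$

**Step 5.** *Choice of $\beta$.* Averaging also over $\omega$, put
$$\psi(\beta)=\mathbb E\log(1/w(a)),\qquad t(\beta)=\mathbb E\dim X.$$
The piece $V_{\overline{\mathbb Q}}$ gives $\psi(\beta_0)\le\beta_0d\le\frac\eta{16}\log M$. Keeping the coefficients $\pi_X$ while doubling $\beta$, and applying Jensen's inequality, we get
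$$\psi(2\beta)\le\psi(\beta)+\beta t(\beta).$$
If $\beta\ge\log\ell$, then $\sum_bw(b)\le M^{1-\eta}$ by (3.4). In that case Gibbs' inequality and (3.2) give
$$\psi(\beta)\ge H_1-(1-\eta)\log M\ge\tfrac\eta2\log M.$$
Since $\sum_{j\ge0}(2^j\beta_0)^{-1}\le\eta/8$, there must be some $\beta=2^j\beta_0<\log\ell$ with
$$t(\beta)\ge\beta^{-2}\log M.\tag{3.9}$$

Fix this $\beta$ and put $m=\beta^4$, so that $\log(10m)\le\beta/2$. Take $m$ independent copies $(a_i,\omega_i,X_i)$. Whenever $X_i$ is a small set, replace it by the point $a_i$.

Given all the $\omega_i$ and $X_i$, the points $a_i$ are independent and $\beta$-spread. The entropy of their product is at most $H_m$ on average. By (3.5), (3.2) and (3.9), for large $M$,
$$\mathbb E\dim\overline{X_1\cdots X_m}\le\frac{4H_m}\beta\le16\beta\log M\le\tfrac12mt(\beta).$$
So the left side of (3.1) has expectation at least $\frac12mt(\beta)\ge m\delta d$. Lemma 3.1 follows. ∎

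## Section 4. Proof of Proposition 2, Part II: The torus

From now on we work over $\mathbb C$, and write $\mathbb T=(\mathbb C^*)^Z$.

**Lemma 4.1.** *There are a rich variety $X$ and $m$ partitions of $Z$, each into at most $d$ classes, with the following property. If $\mathcal R\subset\mathbb C^Z$ is the span of the indicator functions of all the classes, then*
$$\dim(V_{\mathbb C}\cap x\mathcal R)\ge\delta d\tag{4.1}$$
*for a Zariski dense set of $x\in X\cap\mathbb T$.*

The first half of the proof attributes a loss of dimension to a torus action. Draisma, Rau and Yuen [D-R-Y] established this principle for amoebas.

**Proof.** Replace the $X_i$ of Lemma 3.1 by their intersections with $\mathbb T$, which are nonempty. Let $Y$ be the closure of $X_1\cdots X_m$ in $\mathbb T$. Let $T$ be the identity component of the stabilizer of $Y$, and $W\subset\mathbb C^Z$ its Lie algebra.

At a smooth point $y\in Y$, let $E_y$ be the tangent space multiplied by $y^{-1}$. For a subtorus $T'$, the condition $\operatorname{Lie}T'\subset E_y$ is closed in $y$. If it holds at every smooth point, then $T'\subset T$. There are countably many subtori. So for very general $y$,
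$$\operatorname{Lie}T'\subset E_y\quad\Longrightarrow\quad T'\subset T.\tag{4.2}$$

Take a very general point $(x_1,\dots,x_m)$ of $\prod X_i$, with product $y$. Let $\Phi$ be an irreducible component, through this point, of the fibre of the product map. By (3.1), $\dim\Phi\ge m\delta d$. Hence some projection $\Phi_i\subset X_i$ has dimension at least $\delta d$. In particular this $X_i$ is rich.

At a general point $(x_1',\dots,x_m')$ of $\Phi$, the tangent space of $X_i$ at $x_i'$ lies in $x_i'E_y$. Let $\chi_z$, $z\in Z$, be the coordinates of the $i$-th factor. If $\lambda\in\mathbb C^Z$ annihilates $E_y$, it follows that
$$\sum_z\lambda_z\,\frac{d\chi_z}{\chi_z}=0\quad\text{on }\Phi.$$
Write $\lambda=\sum_j\theta_j\lambda^{(j)}$, with $\lambda^{(j)}\in\mathbb Z^Z$ and with the $\theta_j$ linearly independent over $\mathbb Q$. Taking residues on a normal compactification of $\Phi$, we see that each monomial $\chi^{\lambda^{(j)}}$ has no zeros or poles. It is therefore constant.

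Thus the characters constant on $\Phi_i$ span a space containing the annihilator of $E_y$. So $\Phi_i\subset x_iT'$ for a subtorus with $\operatorname{Lie}T'\subset E_y$. By (4.2), $\Phi_i\subset V_{\mathbb C}\cap x_iT$. Taking tangent spaces at $x_i$ gives
$$\dim(V_{\mathbb C}\cap x_iW)\ge\delta d.$$
One index $i$ serves for a Zariski dense set of points. Let $X$ be the corresponding variety.

It remains to find partitions with $W\subset\mathcal R$. Let $w\in W\cap\mathbb Z^Z$. Choose a nonempty open subset of $Y$ contained in $X_1\cdots X_m$, and a point $y$ in it. With $\tau$ an indeterminate, $\tau^wy$ is a $\mathbb C(\tau)$-point of the same open set, because it lies on $Y$ and specializes to $y$ at $\tau=1$. Hence
$$\tau^wy=x_1\cdots x_m,\qquad x_i\in X_i\big(\overline{\mathbb C(\tau)}\big).$$

Extend the valuation at $\tau=0$ to the algebraic closure. The coordinates of $x_i$ span a $\mathbb C$-space of dimension at most $d$, and elements with distinct valuations are linearly independent over $\mathbb C$. So $w$ is a sum of $m$ functions on $Z$, each taking at most $d$ values.

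We have shown that $W\cap\mathbb Z^Z$ is covered by the finitely many spaces of the form $\mathcal R$. This lattice is Zariski dense in $W$, so one of them contains $W$. ∎

## Section 5. Proof of Proposition 2, Part III: The subfield

Let $\mu$ be the uniform probability measure on $Z$. For every $S\subset Z$,
$$\dim\{v\in V_{\mathbb C}:\operatorname{supp}v\subset S\}\le\mu(S)\,d.\tag{5.1}$$
Indeed, choose $d$ coordinates that are linearly independent on $V_{\mathbb C}$. Every Galois translate of this set has the same property. The Galois action on $Z$ is transitive, so some translate meets $S$ in at most $\mu(S)d$ points.

**Lemma 5.1.** *There is $\kappa=\kappa(m,\delta)>0$ with the following property. If $x\in\mathbb T$ satisfies (4.1), there are disjoint sets $Z_1,\dots,Z_q\subset Z$ with*
$$q\ge\delta d/5,\qquad\mu(Z_j)\ge\kappa/d,$$
*such that for each $j$ some vector of $V_{\mathbb C}$ equals $x$ on $Z_j$ and vanishes on all the other $Z_{j'}$.*

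**Proof.** Call the classes of the $m$ partitions *atoms*, treating classes of different partitions as different. There are at most $md$ atoms. For a vector $u=(u_\alpha)$ indexed by atoms, put $\hat u=\sum u_\alpha1_\alpha$. By (4.1) there is a space of such vectors, of dimension at least $\delta d$, that is mapped injectively into $V_{\mathbb C}$ by $u\mapsto x\hat u$.

At most $\delta d/4$ atoms have measure exceeding $4m/(\delta d)$. Requiring $u_\alpha=0$ on these leaves a space $U$ with $\dim U\ge3\delta d/4$. We discard these atoms, and let $\mathcal I(z)$ be the set of remaining atoms containing $z$.

**Step 1.** *Grouping the atoms.* For $\tau>0$, join two distinct atoms if $\mu(\alpha\cap\alpha')\ge\tau/d$. The resulting graph has degrees at most $4m^2/(\delta\tau)$. So it has at most $L(\tau)d$ connected vertex sets of size at most $m$, where $L(\tau)$ depends only on $\tau,m,\delta$. Put
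$$\theta=\frac\delta{20m},\qquad\tau'=\min\Big(\frac\tau2,\ \frac{\theta^{2m}\delta}{64mL(\tau)}\Big).$$

Call $z$ *bad* if $\mathcal I(z)$ contains two atoms with $\tau'\le d\,\mu(\alpha\cap\alpha')<\tau$. Start from $\tau=1$ and iterate $\tau\mapsto\tau'$. Each $z$ is bad at most $m^2$ times. So within $\lceil8m^2/\delta\rceil$ steps we reach a $\tau$ for which the bad points have measure at most $\delta/8$. Fix this $\tau$.

For a connected set $J$ of atoms, let $G_J$ consist of the points $z$ that are not bad and for which $J$ is a component of the graph induced on $\mathcal I(z)$. Then
$$\mu(G_J\cap\alpha)\le\tau'/d\qquad(\alpha\notin J).\tag{5.2}$$
Indeed, fix $\alpha'\in J$, so that $G_J\subset\alpha'$. If $G_J$ meets $\alpha$, then $\alpha$ and $\alpha'$ are non-adjacent and share a point that is not bad. Hence $\mu(\alpha\cap\alpha')<\tau'/d$.

Call $J$ *popular* if $\mu(G_J)\ge\delta/(8L(\tau)d)$, and put $\phi_J(u)=\sum_{\alpha\in J}u_\alpha$. Suppose that $\phi_J(u)=0$ for all popular $J$. Then $\hat u$ is supported on the bad points and the unpopular $G_J$, a set of measure at most $\delta/4$. By (5.1), the popular $\phi_J$ therefore have rank at least $\delta d/2$ on $U$. Fix a family $\mathcal J$ of at least $\delta d/2$ popular sets whose forms are independent on $U$.

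**Step 2.** *Isolating the groups.* Form a random set $\mathcal I_0$ by including each atom independently with probability $\theta$. For $J\in\mathcal J$ put
$$Z_J=\{z\in G_J:\mathcal I(z)\setminus J\subset\mathcal I_0\}.$$
The ratio $\mu(Z_J)/\mu(G_J)$ has mean at least $\theta^m$. Its variance is at most the probability that two independent points of $G_J$ share an atom outside $J$. By (5.2), this is at most
$$\frac{m\tau'}{d\,\mu(G_J)}\le\frac{\theta^{2m}}8.$$
By Chebyshev's inequality, with probability at least $\frac12$ we have
$$\mu(Z_J)\ge\frac{\theta^m\delta}{16L(\tau)d}.\tag{5.3}$$

Since $\mathbb E|\mathcal I_0|\le\delta d/20$, we can choose $\mathcal I_0$ so that at least $|\mathcal I_0|+\delta d/5$ members of $\mathcal J$ satisfy (5.3). Let $U'\subset U$ be defined by $u_\alpha=0$ for $\alpha\in\mathcal I_0$. Among those members we find $J_1,\dots,J_q$, with $q\ge\delta d/5$, whose forms remain independent on $U'$.

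For $u\in U'$, the function $\hat u$ is constant on $Z_J$, with value $\phi_J(u)$. Put $Z_j=Z_{J_j}$ and take $u^{(j)}\in U'$ dual to the forms $\phi_{J_j}$. The vectors $x\hat u^{(j)}$ are as required, and their existence shows that the $Z_j$ are disjoint. ∎

**End of the proof of Proposition 2.** There are only finitely many systems $(Z_1,\dots,Z_q)$. So one system serves for a Zariski dense set of $x\in X$.

Let $V_j\subset\mathbb C^{Z_j}$ consist of the restrictions of those vectors of $V_{\mathbb C}$ that vanish on the other $Z_{j'}$. Then $\sum\dim V_j\le d$, so $\dim V_j\le5/\delta$ for some $j$. The condition $x|_{Z_j}\in V_j$ is closed. It therefore holds on all of $X$, and in particular on $B_0=B\cap X$.

If a nonzero vector of $V_j$ vanishes on at least half of $Z_j$, restrict everything to its zero set. This lowers the dimension. After at most $5/\delta$ such restrictions we obtain a set $Z_0$ and a space $V_0\subset\mathbb C^{Z_0}$ with
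$$\mu(Z_0)\ge2^{-5/\delta}\kappa/d,\qquad\dim V_0\le5/\delta,\qquad B_0|_{Z_0}\subset V_0,$$
such that the product of any two nonzero vectors of $V_0$ is nonzero.

Multiplication is then a morphism $\mathbb P(V_0)^2\to\mathbb P(\mathbb C^{Z_0})$. It pulls $\mathcal O(1)$ back to the ample bundle $\mathcal O(1,1)$, so it is finite. Its fibres are linear sections of the Segre variety, so each has at most $4^{5/\delta}$ points.

Let $K_1\subset F$ be the subfield on which all the embeddings in $Z_0$ agree. Then $|Z_0|\le[F:K_1]$, whence
$$[K_1:\mathbb Q]\le1/\mu(Z_0)\le C(\ell)d .$$
Two elements of $B_0$ have the same image in $\mathbb P(V_0)$ exactly when their ratio lies in $K_1$. Let $M_1$ be the largest number of elements of $B_0$ in a dilate of $K_1$. Each element of $BB$ then has at most $4^{5/\delta}M_1$ representations as a product of two elements of $B_0$. Thus
$$M^{2-2\eta}\le|B_0|^2\le4^{5/\delta}M_1M^{1+\gamma},$$
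and $M_1\ge M^{1-3\eta}$ for large $M$. ∎

## Section 6. Proof of Proposition 3

A Euclidean lattice is *stable* if it has determinant $1$ and all its sublattices have determinant at least $1$.

**Fact 3.** *A stable lattice of rank $n$ has covering radius $O(\sqrt n)$.*

This combines Theorem 6.7 of Regev and Stephens-Davidowitz [R-SD] with the slicing theorem of Klartag and Lehec [K-L].

It follows that if all sublattices of a lattice $\Lambda$ of rank $n$ have determinant at least $1$, then
$$\#\{x\in\Lambda:\|x\|\le\sqrt n\}\le C_1^n\tag{6.1}$$
with $C_1$ absolute. Indeed, take the canonical (Harder–Narasimhan) filtration of $\Lambda$, and contract its successive orthogonal pieces until each quotient has determinant $1$. No vector gets longer, and the new lattice is stable. The Voronoi cells of the points being counted have volume $1$ and lie in a ball of radius $O(\sqrt n)$.

**Fact 4** (Hou, Leung and Xiang [H-L-X]). *Let $S,S'$ be nonzero $\mathbb Q$-subspaces of a number field. Let $SS'$ be the span of their products, and $E$ the subfield stabilizing $SS'$. Then $\dim SS'\ge\dim S+\dim S'-\dim E$.*

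**Step 1.** *A dense sublattice.* Let $\mathfrak b$ be the fractional ideal generated by $B$. For $\sigma:K\to\mathbb C$, put $\rho_\sigma=\max_{b\in B}|\sigma b|$. Let $\Lambda_j$ be $\mathfrak b^j$ with the norm $\|x\|^2=\sum_\sigma\rho_\sigma^{-2j}|\sigma x|^2$. Then
$$\det\Lambda_j=\operatorname{rd}(K)^{n/2}e^{-jnh(B)}.\tag{6.2}$$
Multiplication by any $b\in B$ maps $\Lambda_j$ into $\Lambda_{j+1}$ without increasing norms.

In $\Lambda_1$ the elements of $B$ have norm at most $\sqrt n$. By the arithmetic-geometric mean inequality, all nonzero vectors have norm at least $e^{-h}\sqrt n$. Fix an integer $r>2e^h$. The elements of $B$ are then distinct modulo $r\Lambda_1$.

So the sums $\sum_{0\le i<J}r^ib_i$ give $|B|^J$ distinct vectors of norm at most $r^J\sqrt n$. Choose $J$ with $e^{\delta J}>C_1$, and put $s=J\log r$. By (6.1), applied to $e^{-s}\Lambda_1$, the function
$$\log\det\Lambda'-s\operatorname{rank}\Lambda'\tag{6.3}$$
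is negative on some sublattice $\Lambda'\subset\Lambda_1$.

Let $\Lambda_j'\subset\Lambda_j$ be a minimizer of (6.3) of largest possible rank, allowing the zero lattice. It is primitive, and $\Lambda_1'\ne0$. We claim that
$$b\Lambda_j'\subset\Lambda_{j+1}'\qquad(b\in B).\tag{6.4}$$
By minimality, every quotient lattice of $\Lambda_j'$ of rank $u$ has determinant at most $e^{su}$. The same bound then holds for the image of $b\Lambda_j'$ in $\Lambda_{j+1}/\Lambda_{j+1}'$. If this image were nonzero, its preimage in $\Lambda_{j+1}$ would be a minimizer of larger rank. This proves (6.4).

**Step 2.** *Filling the field.* Let $S$ be the span of $B$. Since $|B|\le r^{\dim S}$, we have $\dim S\ge\delta n/\log r$.

Suppose that $S^{j+1}\ne K$, and let $E$ be its stabilizer. Then $E\ne K$, so $S\not\subset E$. Since $1\in S$, this gives $\dim SE\ge2\dim E$. Fact 4, applied to $S^j$ and $SE$, yields
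$$\dim S^{j+1}\ge\dim S^j+\tfrac12\dim S.$$
Hence $S^j=K$ for some $j\le1+2\delta^{-1}\log r$.

By (6.4), $\Lambda_{j+1}'$ has full rank, so $\det\Lambda_{j+1}\le e^{sn}$. Now (6.2) gives $\operatorname{rd}(K)\le e^{2s+2(j+1)h}$. ∎

## Section 7. Remarks

(1) The "if" part of the Corollary is the unit construction of [B-S-S-Z]. We include a version valid for any signature.

Let $K$ have degree $n\ge20$ and $\operatorname{rd}(K)\le D$. Form at least $n/5$ disjoint pairs of archimedean places, each pair consisting of places of the same type. Let $Y$ be a large integer. Consider the vectors $(y_\sigma)$ equal to $(2j,-2j)$ on each pair, for some integer $0\le j<Y$ depending on the pair, and zero elsewhere.

For each such vector, Minkowski's theorem gives a nonzero $x\in\mathcal O_K$ with $|\sigma x|\le\sqrt D\,e^{y_\sigma}$. The numbers $t_\sigma=\frac12\log D+y_\sigma-\log|\sigma x|$ are non-negative, with sum at most $\frac n2\log D$. The ideal $(x)$ has norm at most $D^{n/2}$, so it takes at most $(\zeta(2)D)^n$ values.

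Fix the most popular value of this ideal together with the vector $(\lfloor t_\sigma\rfloor)$, and take ratios. This shows that
$$A=\{u\in\mathcal O_K^*:\ |\log|\sigma u||\le2Y\text{ for all }\sigma\}$$
has at least $C(D)^{-n}Y^{n/5}$ elements. Choose $Y=Y(c,D)$ so that $|A|^c\ge e^{4n}$.

Cutting $[-4Y,4Y]^n$ into $4^n$ cubes gives $|AA|\le4^n|A|$. Distinct algebraic integers differ by at least $1$ in some embedding, so $|kA|\le(5ke^{2Y})^{2n}$. Hence (1.1) holds for every $k\ge5e^{2Y}$.

(2) Only finitely many abelian number fields have root discriminant below a given bound (see [Le]). Suppose that the algebraic numbers in a field $L\subset\mathbb C$ all lie in cyclotomic fields. Then for every $k$ and every sufficiently large $A\subset L$, the bound $|AA|\le|A|^{1+c}$ implies $|kA|>|A|^{c\log k}$. Here $c$ is absolute, and in particular independent of $k$. Over $\mathbb R$ this is false, by [B-S-S-Z].

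(3) The argument needs both conditions in (1.1). It does not classify the sets with $\max(|A+A|,|AA|)\le N^{2-c}$, and it leaves the Erdős–Szemerédi conjecture for integers open. The dependence of $C$ on $k$ is very poor, mainly because of Lemma 5.1.
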